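\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bF}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\GF}{GF}

\begin{document}

\sloppy

\title[Blow-ups in binary geometries]{An analogue of Nikiforov's
blow-up theorem for binary geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{05B35, 05D10, 11B30}
\keywords{matroids, projective geometries, blow-ups, critical exponent,
vector space Ramsey numbers, polynomial method}

\begin{abstract}
For a set $H$ of points spanning $\PG(r-1,2)$, let $H[k]$ be its preimage
under projection of $\PG(r+k-1,2)$ from a rank-$k$ flat. We show that, if a
proportion $\alpha$ of the linear maps $\bF_2^r\to\bF_2^n$ send $H$ into a
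set $M$, then $M$ contains $H[k]$ with
$$k=\Omega\left(\log\frac{n}{\log(2/\alpha)}\right),$$
and that this order is best possible. In fact, the density of $H[k]$ in $M$
is at least a fixed power of the density of $H$. We deduce new polynomial
removal lemmas, and our method shows that binary vector space Ramsey numbers
are at most singly exponential in the number of colours. The proof iterates
the polynomial method of Croot, Lev and Pach.
\end{abstract}

\maketitle

\section{Introduction}

Projection from a rank-$k$ flat maps the other points of $\PG(r+k-1,2)$ onto
$\PG(r-1,2)$, and each point of the image has $2^k$ preimages. If $H$ is a
set of points spanning $\PG(r-1,2)$, we call its preimage $H[k]$ a
{\em blow-up} of $H$. We prove that many copies of $H$ force a large blow-up.

\begin{theorem}[Main Theorem]\label{main}
Let $H$ be a binary geometry of rank $r$ and critical exponent $c\ge1$, and
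let $M$ be a set of points in $\PG(n-1,2)$. Suppose that a proportion at
least $\alpha>0$ of the linear maps $\bF_2^r\to\bF_2^n$ send $H$ into $M$. If
$k\ge0$ is an integer with
$$n\ge r+2^{4^{c+1}k}\log(2/\alpha),$$
then $M$ contains $H[k]$.
\end{theorem}

Logarithms are to base $2$. For fixed $H$, the theorem gives $k$ of order
$\log\big(n/\log(2/\alpha)\big)$, and Proposition~\ref{random} shows that no
larger order is possible.

The question comes from the geometric Erd\H os--Stone theorem of Geelen and
Nelson~\cite{gn}. In the binary case, that theorem finds the blow-ups of
$\PG(c-1,2)$ in every large set whose density exceeds $1-2^{1-c}$ by a
constant. Theorem~\ref{main} shows that copies of $\PG(c-1,2)$ are all that
is needed, even when their density is exponentially small in $n$.

We identify the points of $\PG(n-1,2)$ with the nonzero vectors of $\bF_2^n$.
A {\em geometry} of {\em rank} $r$ is a set $H$ of nonzero vectors spanning
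$\bF_2^r$; thus $H[k]=H\times\bF_2^k$. A {\em homomorphism} from $H$ to a set
$M$ of points in $\PG(n-1,2)$ is a linear map $\phi\colon\bF_2^r\to\bF_2^n$
with $\phi(H)\subseteq M$. We write $\tau(H,M)$ for the proportion of linear
maps that are homomorphisms, and say that $M$ {\em contains} $H$ if some
homomorphism is injective. The proportion of linear maps that fail to be
injective is less than $2^{r-n}$. The {\em critical exponent} of $H$ is the
least $c$ for which there are $c$ linear functionals with no common zero in
$H$; equivalently, it is the least $c$ for which $H$ has a homomorphism to
$\PG(c-1,2)$. A {\em circuit} is a geometry of the form
$\{e_1,\dots,e_{g-1},e_1+\dots+e_{g-1}\}$ with $g\ge3$.

The counting form of Theorem~\ref{main} decides exactly when the density of
one geometry is bounded below by a power of the density of another.

\begin{theorem}\label{dom}
For nonempty geometries $N$ and $H$, the following are equivalent.
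\begin{enumerate}
\item There is a homomorphism from $N$ to $H$.
\item There is a constant $C>0$ such that $\tau(N,M)\ge\tau(H,M)^C$ for all $M$.
\item There is $\epsilon>0$ such that, for all large $n$, each set $M$ of
points in $\PG(n-1,2)$ that does not contain $N$ has
$\tau(H,M)\le2^{-\epsilon n}$.
\end{enumerate}
\end{theorem}

This yields removal lemmas with polynomial bounds. The next result applies,
for example, to every geometry of critical exponent $2$ that contains a
triangle, such as the cycle matroid of $K_4$.

\begin{theorem}\label{removal}
Let $N$ be a geometry that has a homomorphism to a circuit that it contains.
There is a constant $C$ such that, if $0<\epsilon<1$ and at least
$\epsilon2^n$ points must be deleted from $M\subseteq\PG(n-1,2)$ to obtain a
set not containing $N$, then $\tau(N,M)\ge(\epsilon/2)^C$.
\end{theorem}

Let $R(t;\ell)$ be the least $n$ such that every colouring of the points of
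$\PG(n-1,2)$ with $\ell$ colours has a monochromatic rank-$t$ flat. Our method
gives a bound that is singly exponential in $\ell$ for each $t$.

\begin{theorem}\label{ramsey}
For all positive integers $t$ and $\ell$, we have
$R(t;\ell)\le 2^{8t4^t\ell}$.
\end{theorem}

The model for Theorem~\ref{main} is the following strengthening of the
Erd\H os--Stone theorem for graphs, due to Nikiforov~\cite{nik}.

\begin{theorem}[Nikiforov]
For each $h$-vertex graph $H$ and each $\alpha>0$ there is $a>0$ such that, for
large $n$, every $n$-vertex graph with at least $\alpha n^h$ copies of $H$
contains the graph obtained from $H$ by replacing each vertex with
$\lfloor a\log n\rfloor$ copies of itself.
\end{theorem}

\section{Old results}

Bose and Burton~\cite{bb} found the largest sets not containing a given
projective geometry. Geelen and Nelson~\cite{gn} extended this, asymptotically,
to every excluded geometry over every finite field. The binary case of their
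theorem can be put as follows.

\begin{theorem}\label{gnthm}
Let $c\ge1$, $k\ge0$ and $\epsilon>0$. If $n$ is large enough, then every set
of at least $(1-2^{1-c}+\epsilon)2^n$ points in $\PG(n-1,2)$ contains
$\PG(c-1,2)[k]$.
\end{theorem}

Their bound on $n$ is a tower of height $c$. The case $c=1$ is due to Bonin and
Qin~\cite{bq}, and for $c=1$ Theorem~\ref{main} is an easy consequence of the
Cauchy--Schwarz inequality. For general $c$, a qualitative version of
Theorem~\ref{main} can be deduced from the counting lemma of Luo~\cite{luo}
(see also~\cite{llnn}), which rests on higher-order Fourier regularity and
gives nothing close to a polynomial bound.

The numbers $R(t;\ell)$ exist by the theorem of Graham, Leeb and
Rothschild~\cite{glr}. Frederickson and Yepremyan~\cite{fy} bounded them by a
tower of height $(\ell-1)(t-1)+1$, and Bishnoi and Kucheriya~\cite{bk} by a
tower of height $2^{t-1}-1$ with top entry $O_t(\ell\log\ell)$. For $t\ge3$
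the latter bound is at least doubly exponential in $\ell$.

Theorem~\ref{removal} was known when $N$ is itself a circuit, by the following
result of Fox, Lov\'asz and Sauermann~\cite{fls}. The case $g=3$ is due to Fox
and Lov\'asz~\cite{fl}.

\begin{theorem}\label{flsthm}
For each $g\ge3$ there is a constant $C$ such that, for $0<\epsilon<1$ and
$X_1,\dots,X_g\subseteq\bF_2^n$, either $x_1+\dots+x_g=0$ has at least
$\epsilon^C2^{(g-1)n}$ solutions with $x_i\in X_i$ for all $i$, or all
solutions can be destroyed by deleting fewer than $\epsilon2^n$ elements from
each $X_i$.
\end{theorem}

The closest precursor of our proof is a theorem of Pohoata and
Zakharov~\cite{pz} on the {\em skew corners} of Pratt~\cite{pratt}. They
proved it by the polynomial method of Croot, Lev and Pach~\cite{clp} and
Ellenberg and Gijswijt~\cite{eg}.

\begin{theorem}\label{pzthm}
There is $\epsilon>0$ such that every $B\subseteq\bF_2^n\times\bF_2^n$ with
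$|B|>3\cdot2^{(2-\epsilon)n}$ has members $(x,y)$, $(x,y+d)$ and $(x+d,y')$
with $d\ne0$.
\end{theorem}

Beker~\cite{beker} showed that there is no such power saving in the integers.
Theorem~\ref{pzthm} would be enough for the case $c=2$ of Theorem~\ref{main},
up to the constant. For larger $c$ we need skew corners in $c$ dimensions. The
new ingredient is a form of the argument that can be iterated: it takes in a
family of low-degree polynomials and returns a single one. To pass from
existence to counting we use subspace sampling and a power trick, as Fox and
Lov\'asz do in~\cite{fl}.

\section{New results}

We obtain Theorem~\ref{main} from the following inequality.

\begin{theorem}[Counting form of Theorem~\ref{main}]\label{main2}
Let $c\ge1$ and $K=2^{4^{c+1}}$. If $H$ is a nonempty geometry of critical
exponent at most $c$, then
$$\tau(H[k],M)\ge\tau(H,M)^{K^k}$$
for all $k\ge0$ and all sets $M$ of points in $\PG(n-1,2)$.
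\end{theorem}

Let $W$ be a vector space of dimension $w\ge1$ over $\bF_2$. Once a basis is
chosen, each function $W\to\bF_2$ is a unique linear combination of the
monomials $x^S=\prod_{i\in S}x_i$, and its degree does not depend on the basis.
Let $\cP_a$ be the space of functions of degree at most $a$, and let
$\langle f,g\rangle=\sum_{x\in W}f(x)g(x)$. For integers $0\le a<w$, the duality
of Reed--Muller codes states that
\begin{equation}\label{dual}
\cP_a^\perp=\cP_{w-a-1}.
\end{equation}
We also use the standard estimates
\begin{equation}\label{dims}
\dim\cP_{w/2-s}\le2^we^{-2s^2/w}
\quad\text{and}\quad
\dim\cP_{\theta w}\le(e/\theta)^{\theta w}\le2^{2\sqrt\theta\,w}
\end{equation}
for $s\ge0$ and $0<\theta\le1$; the first is Hoeffding's inequality.

A polynomial $\Phi$ {\em certifies} a set $Z\subseteq W$ if $\Phi(0)=1$ and
$\Phi$ vanishes outside $Z$. Every set containing $0$ is certified by the
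indicator function of $0$, which has degree $w$. A product of certificates
certifies the intersection of the corresponding sets. By~\eqref{dual}, a
polynomial of degree less than $w$ takes the value $1$ an even number of times.
Hence {\em a set certified by a polynomial of degree less than $w$ contains a
nonzero vector}.

The next lemma is the step that we iterate.

\begin{lemma}\label{step}
Let $\theta$ be a real number with $\theta w\ge1$, and let $A\subseteq W$ satisfy
$|A|\ge2^{-\theta w}|W|$. For each $x\in A$, let $Z_x\subseteq W$ be certified
by a polynomial of degree at most $\theta w$. Then
$$Z=\{d\in W:\text{there is $x\in A$ with $x+d\in A$ and $d\in Z_x$}\}$$
is certified by a polynomial of degree at most $4\theta^{1/4}w$.
\end{lemma}

\begin{proof}
Since $0\in Z$, we may assume that $4\theta^{1/4}<1$. Write the certificate for
$Z_x$ as
$$\Phi_x(d)=\sum_{|S|\le\theta w}c_S(x)\,d^S,$$
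and put $c_S(x)=0$ for $x\notin A$. Let $s=\frac32\theta^{1/4}w$ and
$a=\lfloor w/2-s\rfloor$, so that $0\le a<w$. Inside the $|A|$-dimensional space
of functions that vanish outside $A$, define
\begin{align*}
U_1&=\{f: fc_S\in\cP_a^\perp\text{ for all $S$ with }|S|\le\theta w\},\\
U_2&=\{g: g\in\cP_a^\perp\}.
\end{align*}
By~\eqref{dims}, the sum of the codimensions of $U_1$ and $U_2$ is at most
$$(\dim\cP_{\theta w}+1)\dim\cP_a
\le2^{1+2\sqrt\theta\,w}\cdot2^{w-\frac92\sqrt\theta\,w}
<2^{w-\theta w}\le|A|,$$
where the strict inequality uses $1\le\theta w\le\sqrt\theta\,w$. So
$\dim U_1+\dim U_2>|A|$. The form $\langle\cdot,\cdot\rangle$ is nondegenerate
on the functions that vanish outside $A$, so there are $f\in U_1$ and $g\in U_2$
with $\langle f,g\rangle=1$. Let
$$\Psi(d)=\sum_{x\in A}f(x)\,\Phi_x(d)\,g(x+d).$$
Then $\Psi(0)=\langle f,g\rangle=1$. If $\Psi(d)=1$, then some term of the sum
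is nonzero, so $d\in Z$. Thus $\Psi$ certifies $Z$.

To bound its degree, write $\Psi(d)=\sum_Sd^S\Psi_S(d)$, where
$$\Psi_S(d)=\sum_{x\in W}f(x)c_S(x)\,g(x+d).$$
By~\eqref{dual}, $g$ has degree at most $w-a-1$, so $g(x+d)$ is a linear
combination of monomials $x^Td^{T'}$ with $|T|+|T'|\le w-a-1$. Those with
$|T|\le a$ contribute nothing to $\Psi_S$, because $fc_S\in\cP_a^\perp$. The
others have $|T'|\le w-2(a+1)<2s$. Therefore $\Psi$ has degree at most
$\theta w+2s\le4\theta^{1/4}w$.
\end{proof}

Let $B\subseteq W^c$. Call $d\in W$ an {\em offset} of $B$ if there is
$v=(v_1,\dots,v_c)\in B$ such that, for each $i\in\{1,\dots,c\}$, some member of
$B$ begins with
$$(v_1,\dots,v_{i-1},v_i+d).$$
We call $v$ a {\em witness} for $d$. When $c=2$ this is a skew corner, so the
following result extends Theorem~\ref{pzthm} to all dimensions.

\begin{theorem}\label{skew}
Let $c\ge0$ and $\theta w\ge1$. If $B\subseteq W^c$ and
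$|B|\ge2^{-\theta w}|W|^c$, then the set of offsets of $B$ is certified by a
polynomial of degree at most $8\theta^{4^{-c}}w$.
\end{theorem}

\begin{proof}
We use induction on $c$. If $c=0$, then every $d$ is an offset and the constant
$1$ is a certificate. Let $c\ge1$. Since $0$ is an offset, we may assume that
$\theta<1/8$, as otherwise the stated bound is at least $w$.

For $x\in W$, let $B_x=\{u\in W^{c-1}:(x,u)\in B\}$, and let $A$ be the set of
$x$ with $|B_x|\ge2^{-\theta w-1}|W|^{c-1}$. Then $|A|\ge2^{-\theta w-1}|W|$.
Since $\theta w+1\le2\theta w$, induction shows that, for each $x\in A$, the set
$Z_x$ of offsets of $B_x$ is certified by a polynomial of degree at most
$\eta w$, where
$$\eta=8(2\theta)^{4^{1-c}}\ge2\theta.$$
Apply Lemma~\ref{step} with $\eta$ in place of $\theta$. The resulting set $Z$
has a certificate of degree at most
$$4\eta^{1/4}w=4\cdot8^{1/4}\cdot2^{4^{-c}}\theta^{4^{-c}}w
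\le8\theta^{4^{-c}}w.$$
Suppose that $d\in Z$. Choose $x\in A$ with $x+d\in A$ and $d\in Z_x$, and let
$u\in B_x$ be a witness for $d$. Since $B_{x+d}$ is nonempty, $(x,u)$ is a
witness for $d$ in $B$. So $Z$ consists of offsets of $B$.
\end{proof}

We return to geometries. A vector $d\in\bF_2^n$ {\em doubles} a homomorphism
$\phi$ from $H$ to $M$ if $\phi(p)+d\in M$ for every $p\in H$. Let $\rho(d)$ be
the proportion of all linear maps $\bF_2^r\to\bF_2^n$ that are homomorphisms
doubled by $d$. A homomorphism from $H[1]$ to $M$ is the same thing as a pair
$(\phi,d)$ in which $d$ doubles $\phi$, so
\begin{equation}\label{avg}
\tau(H[1],M)=2^{-n}\sum_{d\in\bF_2^n}\rho(d).
\end{equation}

\begin{lemma}\label{popular}
Let $H$ have critical exponent at most $c$, and let $\tau(H,M)\ge2^{-\delta}$,
where $\delta\ge1$. For each subspace $W$ of $\bF_2^n$ of dimension $w\ge1$, the
set
$$\{d\in W:\rho(d)\ge2^{-\delta-w-1}\}$$
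is certified by a polynomial on $W$ of degree at most
$8(2\delta/w)^{4^{-c}}w$.
\end{lemma}

\begin{proof}
Call $d\in W$ {\em rare} if $\rho(d)<2^{-\delta-w-1}$. Let $\cB$ be the set of
homomorphisms from $H$ to $M$ that are not doubled by any rare vector. There
are at most $2^w$ rare vectors, so $\cB$ comprises a proportion at least
$2^{-\delta-1}\ge2^{-2\delta}$ of all linear maps.

Let $\xi_1,\dots,\xi_c$ be linear functionals with no common zero in $H$. For a
linear map $\phi$ and a tuple $v\in W^c$, define the linear map $\phi_v$ by
$$\phi_v(p)=\phi(p)+\sum_{i=1}^c\xi_i(p)v_i.$$
If $\phi$ is uniformly random, then so is $\phi_v$ for each fixed $v$. Hence we
can fix $\phi$ so that $B=\{v\in W^c:\phi_v\in\cB\}$ has size at least
$2^{-2\delta}|W|^c$. By Theorem~\ref{skew} with $\theta=2\delta/w$, it suffices
to show that no offset of $B$ is rare.

Let $d$ be an offset with witness $v$, and let $p\in H$. Let $i$ be the largest
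index with $\xi_i(p)=1$, and choose $v'\in B$ beginning with
$(v_1,\dots,v_{i-1},v_i+d)$. Then
$$\phi_v(p)+d=\phi_{v'}(p)\in M.$$
Thus $d$ doubles $\phi_v$. Since $\phi_v\in\cB$, the vector $d$ is not rare.
\end{proof}

If $1\le w\le n$ and a set $D$ of nonzero vectors meets every $w$-dimensional
subspace of $\bF_2^n$, then averaging over these subspaces gives
\begin{equation}\label{block}
|D|\ge\frac{2^n-1}{2^w-1}\ge2^{n-w}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main2}]
Every blow-up of $H$ has critical exponent at most $c$, and
$H[k+1]=(H[k])[1]$, so it suffices to treat $k=1$. We first show that, for each
positive integer $\delta$ and each $M$,
\begin{equation}\label{weak}
\tau(H,M)\ge2^{-\delta}\quad\text{implies}\quad\tau(H[1],M)\ge2^{-K\delta}.
\end{equation}
Let $w=4\cdot8^{4^c}\delta$, and note that $2w+\delta+1\le K\delta$. If $n<w$,
then the term $d=0$ of~\eqref{avg} is already at least
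$2^{-w-\delta}\ge2^{-K\delta}$. Suppose that $n\ge w$. Since
$8(2\delta/w)^{4^{-c}}<1$, Lemma~\ref{popular} shows that every $w$-dimensional
subspace contains a nonzero $d$ with $\rho(d)\ge2^{-\delta-w-1}$.
By~\eqref{avg} and~\eqref{block},
$$\tau(H[1],M)\ge2^{-w}\cdot2^{-\delta-w-1}\ge2^{-K\delta},$$
which proves~\eqref{weak}.

Now let $\alpha=\tau(H,M)$; we may assume that $\alpha>0$. The Cartesian power
$M^m\subseteq\bF_2^{nm}$ satisfies $\tau(N,M^m)=\tau(N,M)^m$ for every geometry
$N$. Applying~\eqref{weak} to $M^m$ with
$\delta=\lfloor m\log(1/\alpha)\rfloor+1$ gives
$\tau(H[1],M)^m\ge2^{-K}\alpha^{Km}$. Take $m$-th roots and let $m\to\infty$.
\end{proof}

The results of the introduction now follow.

\begin{proof}[Proof of Theorem~\ref{main}]
With $K=2^{4^{c+1}}$, the hypothesis gives $n\ge r+k+K^k\log(1/\alpha)$. By
Theorem~\ref{main2}, $\tau(H[k],M)\ge\alpha^{K^k}\ge2^{r+k-n}$. This exceeds the
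proportion of linear maps $\bF_2^{r+k}\to\bF_2^n$ that are not injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dom}]
Let $N$ and $H$ have ranks $s$ and $r$. If $f$ is a homomorphism from $N$ to
$H$, then $x\mapsto(f(x),x)$ is an injective homomorphism from $N$ to $H[s]$.
Composing it with a uniformly random linear map gives a uniformly random linear
map, so $\tau(N,M)\ge\tau(H[s],M)$. Thus (1) implies (2), by
Theorem~\ref{main2}.

If $M$ does not contain $N$, then $\tau(N,M)\le2^{s-n}$, so (2) implies (3).

Finally, suppose that (1) fails. For $n\ge r$, the set $M=H[n-r]$ has a
homomorphism to $H$, so it does not contain $N$. But $\tau(H,M)\ge2^{-r^2}$, so
(3) fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{removal}]
Let $H$ be the circuit in question, and let $g=|H|$. Then
$2^{(g-1)n}\tau(H,M)$ is the number of solutions of $x_1+\dots+x_g=0$ in $M$.
Apply Theorem~\ref{flsthm} with $X_1=\dots=X_g=M$ and with $\epsilon/g$ in place
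of $\epsilon$. In the second outcome, deleting fewer than $\epsilon2^n$ points
from $M$ would leave a set not containing $H$, and so not containing $N$. Hence
$\tau(H,M)\ge(\epsilon/g)^{C'}$ for a constant $C'$. Since
$\epsilon/g\ge(\epsilon/2)^{\log g}$, the result follows from
Theorem~\ref{dom}.
\end{proof}

For the Ramsey theorem we multiply certificates, so as to double flats of all
colours with the same vector.

\begin{proof}[Proof of Theorem~\ref{ramsey}]
Let $L=2^{7\cdot4^t}$ and $w_s=\ell L^s$. Suppose that $n\ge2^{8t4^t\ell}$, so
that $n\ge w_{t\ell}$, and let $M_1,\dots,M_\ell$ be the colour classes of a
colouring of $\PG(n-1,2)$. Write $P_j=\PG(j-1,2)$, with $P_0$ the empty
geometry of rank $0$. Every homomorphism from $P_j$ to $M_i$ is injective, so it
suffices to find $i$ with $\tau(P_t,M_i)>0$.

We maintain an integer $j_i$ for each colour $i$. Initially all $j_i$ are $0$,
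and each of the steps $s=1,2,\dots$ increases one of them by $1$. If $j_i>0$,
let $s_i$ be the last step at which $j_i$ was increased. We will ensure that
\begin{equation}\label{inv}
\tau(P_{j_i},M_i)\ge2^{-4w_{s_i}}\quad\text{whenever }j_i>0.
\end{equation}
We stop when some $j_i$ reaches $t$, which takes at most $t\ell$ steps.

Consider step $s$, and let $w=w_s\le n$. Let $\rho_i$ be the function $\rho$ for
$H=P_{j_i}$ and $M=M_i$; if $j_i=0$, then $\rho_i$ is identically $1$. Let $W$ be
a $w$-dimensional subspace. For each $i$ with $j_i>0$, apply
Lemma~\ref{popular} with $c=t$ and $\delta=4w_{s_i}$. Since
$4w_{s_i}+1\le w$, the set $\{d\in W:\rho_i(d)\ge2^{-2w}\}$ has a certificate of
degree at most
$$8\big(8L^{s_i-s}\big)^{4^{-t}}w\le64\cdot2^{-7(s-s_i)}w.$$
The numbers $s-s_i$ are distinct positive integers, so the product of these
certificates has degree at most $\frac{64}{127}w<w$. Therefore $W$ meets the set
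$$D=\{d\ne0:\rho_i(d)\ge2^{-2w}\text{ for every colour }i\}.$$
By~\eqref{block}, some colour $i$ has
$|D\cap M_i|\ge2^{n-w}/\ell\ge2^{n-2w}$. The geometry $P_{j_i+1}$ consists of
$P_{j_i}[1]$ and the centre of projection, so
$$\tau(P_{j_i+1},M_i)=2^{-n}\sum_{d\in M_i}\rho_i(d)\ge2^{-4w}.$$
We may therefore increase $j_i$ while maintaining~\eqref{inv}.
\end{proof}

We end by discussing the bounds. First, Theorem~\ref{main} contains
Theorem~\ref{gnthm}. Suppose that $|M|\ge(1-2^{1-c}+\epsilon)2^n$, and choose the
images of $c$ basis vectors one at a time. The $i$-th must avoid $2^{i-1}$
translates of $\bF_2^n\setminus M$, so
$$\tau(\PG(c-1,2),M)\ge\prod_{i=1}^c\big(1-2^{i-c}+2^{i-1}\epsilon\big)
\ge\epsilon.$$
Hence $n\ge c+2^{4^{c+1}k}\log(2/\epsilon)$ suffices in Theorem~\ref{gnthm}.

Second, the rank in Theorem~\ref{main} must be exponential in $k$ and linear in
$\log(1/\alpha)$.

\begin{proposition}\label{random}
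Let $H$ be a nonempty geometry of rank $r$. Let $0<\alpha\le1/8$ and $k\ge3$,
and suppose that
$$r<n\le\frac{2^k\log(1/\alpha)}{6(r+k)}.$$
Then some set $M$ of points in $\PG(n-1,2)$ has $\tau(H,M)\ge\alpha$ and does
not contain $H[k]$.
\end{proposition}

\begin{proof}
Put each point in $M$ independently with probability $(4\alpha)^{1/|H|}$. At
least half of the linear maps $\bF_2^r\to\bF_2^n$ are injective, so the expected
value of $\tau(H,M)$ is at least $2\alpha$. Let $X$ count the injective
homomorphisms from $H[k]$ to $M$. Its expected value is at most
$$2^{(r+k)n}(4\alpha)^{2^k}\le\alpha^{-2^k/6}\,\alpha^{2^k/3}\le\alpha.$$
So some $M$ has $\tau(H,M)-X\ge\alpha$, and this forces $X=0$.
\end{proof}

Third, the exponent in Theorem~\ref{main2} must grow with the critical
exponent.

\begin{proposition}\label{expo}
Let $H=\PG(c-1,2)$. If $\tau(H[1],M)\ge\tau(H,M)^K$ for all $M$, then
$K\ge2^{c-1}+1$.
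\end{proposition}

\begin{proof}
Let $n=(2^c-1)a$, and let $M$ be the set of vectors of Hamming weight
$2^{c-1}a$. A linear map $\phi\colon\bF_2^c\to\bF_2^n$ is a list of functionals
$\xi_1,\dots,\xi_n$, and it is a homomorphism exactly when
$\sum_i(-1)^{\xi_i(p)}=-a$ for all $p\ne0$. By Fourier inversion, this happens
exactly when each nonzero functional occurs $a$ times and the zero functional
does not occur. Hence $\tau(H,M)=(1-2^{-c})^{n+o(n)}$ as $a\to\infty$.

If $d$ doubles $\phi$, then $\sum_{i:d_i=1}(-1)^{\xi_i(p)}=0$ for all $p\ne0$.
So all $2^c$ functionals, including zero, occur equally often on the support of
$d$, and therefore $d=0$. Thus $\tau(H[1],M)=2^{-n}\tau(H,M)$, and
$$1\le(K-1)\log\frac1{1-2^{-c}}\le(K-1)2^{1-c}.\qedhere$$
\end{proof}

Our value of $K$ is doubly exponential in $c$, and we do not know whether a
singly exponential value is possible. Nor do we know whether $R(t;\ell)$ is
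polynomial in $\ell$ for each fixed $t\ge3$. Finally, the results here are for
$\GF(2)$ only. Over $\GF(q)$ a blow-up replaces each point by $q$ collinear
points, whereas Lemma~\ref{step} supplies two. For $q\ge4$, even the case $c=1$
of Theorem~\ref{main2} would give an exponential saving for subsets of
$\bF_q^n$ with no affine line, which we believe is open.

\end{document}
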